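\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\jk}{\langle k\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\allowdisplaybreaks

\title{Validity of Steady Prandtl Layer Expansions\\ with Reversed Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

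\begin{document}
\maketitle

\begin{abstract}
We justify the Prandtl expansion for the 2D steady Navier-Stokes equations when the boundary layer contains reversed flow. The wall is motionless and may have any finite length $L$, the no-slip condition holds, and there is no external force. The layer is any smooth solution of the Prandtl equations, under an irrotational outer flow, with negative wall shear and a nondegenerate line of reversal. Stewartson's reversed Falkner-Skan profiles are included. The error is $O(\sqrt\eps)$ in $L^\infty$, where $\eps$ is the viscosity. The proof constructs a right inverse of the linearized operator that is bounded uniformly in $\eps$. It uses a parametrix at high tangential frequencies and backward uniqueness for the adjoint Prandtl equation at low frequencies.
\end{abstract}

\section{Introduction and Notation}

We study steady incompressible flows in a plane domain $\Omega$ adjacent to a motionless wall:
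\begin{equation}\label{NS}
\begin{gathered}
\mathbf u^{NS}\cdot\nabla\mathbf u^{NS}+\nabla P^{NS}=\eps\Delta\mathbf u^{NS},\qquad \nabla\cdot\mathbf u^{NS}=0\quad\text{in }\Omega,\\
\mathbf u^{NS}=0\quad\text{on the wall}.
\end{gathered}
\end{equation}
Prandtl's theory describes such flows, for small $\eps$, by an Euler flow and a layer of thickness $\sqrt\eps$. Guo and Iyer \cite{GI} justified this description for the Blasius layer on a short wall. Their theorem and its successors concern attached layers, in which the fluid moves downstream. Beyond a separation point the fluid next to the wall moves upstream. The Prandtl equations then cease to be an evolution in $x$, and the positivity behind the known stability estimates is lost. They still have smooth solutions in this regime. The question answered here is whether those solutions describe Navier-Stokes flows.

We first fix the outer flow. Let $L>0$ be arbitrary, and let $I'$ be a compact interval whose interior contains $I:=[0,L]$. Let $Z$ be a smooth embedding of $I'\times[0,Y_0]$ into $\mathbb C$, holomorphic in $x+iY$ in the interior. Set
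\[
\Omega:=Z\big((0,L)\times(0,Y_0)\big),\qquad \text{wall}:=Z\big((0,L)\times\{0\}\big).
\]
Let $\mathbf u^E$ be the Euler flow with velocity potential $x$ and stream function $Y$. Its speed is $q_e=1/|Z'|$. Every smooth irrotational flow that slips along an arc without stagnating has this form near the arc. Thus the wall may be curved and the pressure gradient may have either sign. These coordinates are classical in boundary layer theory; see \cite{Kaplun}.

Put $y=Y/\sqrt\eps$, and write the stream function of $\mathbf u^{NS}$ as $\sqrt\eps\,\psi(x,y)$. Then
\begin{equation}\label{scaled}
\mathbf u^{NS}=u^\eps\,\mathbf u^E+\sqrt\eps\,v^\eps\,(\mathbf u^E)^\perp,\qquad [u^\eps,v^\eps]=[\psi_y,-\psi_x].
\end{equation}
Let $\Delta_\eps=\p_y^2+\eps\p_x^2$. The vorticity transport equation is conformally invariant and $\Omega$ is simply connected, so \eqref{NS} is equivalent to
\begin{equation}\label{vort}
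\psi_y\omega_x-\psi_x\omega_y=\Delta_\eps\omega,\qquad \omega=q_e^2(x,\sqrt\eps y)\Delta_\eps\psi,\qquad \psi|_{y=0}=\psi_y|_{y=0}=0.
\end{equation}
In the same variables, with $\beta(x)=\p_x\log q_e(x,0)$, the Prandtl equations are
\begin{equation}\label{Pr}
\begin{gathered}
UU_x+VU_y-U_{yy}=\beta(1-U^2),\qquad U_x+V_y=0,\\
[U,V]|_{y=0}=0,\qquad U|_{y=\infty}=1.
\end{gathered}
\end{equation}

\begin{definition}\label{def.layer}
A reversed layer is a smooth solution of \eqref{Pr} on $I'\times[0,\infty)$ with the following properties. For some $\gamma_0>0$ and all $m,n\ge0$,
\begin{equation}\label{decay}
|\p_x^m\p_y^n(U-1)|\le C_{m,n}e^{-\gamma_0y}.
\end{equation}
For each $x\in I'$, the function $U(x,\cdot)$ has exactly one positive zero $y_c(x)$, and
\begin{equation}\label{nondeg}
U_y(x,0)<0<U_y(x,y_c),\qquad U_{yy}(x,y_c)\ne0.
\end{equation}
\end{definition}

\begin{theorem}[Main Theorem]\label{thm.main}
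Let $[U,V]$ be a reversed layer and let $M\ge0$ be an integer. There are $\eps_0,C>0$ such that, for $0<\eps<\eps_0$, the system \eqref{NS} has a smooth solution with
\begin{equation}\label{main1}
\big\|\mathbf u^{NS}-U(x,Y/\sqrt\eps)\,\mathbf u^E\big\|_{L^\infty(\Omega)}\le C\sqrt\eps.
\end{equation}
In the variables \eqref{scaled}, for $0\le m\le M$,
\begin{equation}\label{main2}
|\p_x^m(u^\eps-U)|+|\p_x^m\p_y(u^\eps-U)|+\frac{|\p_x^m(v^\eps-V)|}{1+y}\le C\sqrt\eps.
\end{equation}
In particular, $u^\eps<0$ exactly in a region $0<y<y_c(x)+O(\sqrt\eps)$.
\end{theorem}

Neither $L$ nor the strength of the reversed flow is assumed small, and there is no spectral hypothesis. The last condition in \eqref{nondeg} has a simple meaning. Let $Q(x)=-\int_0^{y_c}U\,dy$ be the reversed flux. Then \eqref{Pr} gives $U_{yy}=Q'U_y-\beta$ at $y=y_c$. So the condition holds whenever the pressure gradient is adverse and the reversed flux does not decrease.

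The classical examples come from the Falkner-Skan equation
\begin{equation}\label{FS}
f'''+ff''+\mathsf b(1-f'^2)=0,\qquad f(0)=f'(0)=0,\qquad f'(\infty)=1.
\end{equation}
For $\mathsf b<0$, Stewartson \cite{St} found a branch of solutions with $f''(0)<0$. Hastings \cite{Ha} proved its existence for small $|\mathsf b|$.

\begin{corollary}\label{cor.FS}
Let $f$ solve \eqref{FS} with $\mathsf b<0$, $f''(0)<0$, $|f'|<1$, and $f'\to1$ exponentially. For all $x_0,L>0$, Theorem \ref{thm.main} applies to the layer $U=f'\big(y/\sqrt{2(x+x_0)}\big)$ on the flat wall given by $Z=(x+x_0+iY)^{1-\mathsf b/2}$.
\end{corollary}

The scope of the theorem is limited in three ways. It is an existence statement: no data are prescribed on the three artificial sides of $\Omega$, and uniqueness is not asserted. The outer flow is irrotational. Finally, it covers compact pieces of the reversed region, but not a separation or reattachment point itself, where $U_y(x,0)=0$.

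\subsection{Notation}\label{sec.not}

We extend the coefficients periodically in $x$. Regard $I'$ as an arc of a circle $\T$. Choose a smooth map $\zeta:\T\to I'$ equal to the identity near $I$, and replace $U(x,y)$ by $U(\zeta(x),y)$. Put $\Psi=\int_0^yU$ and $V=-\Psi_x$. Choose $j\in C_c^\infty(\T\times[0,\infty))$ equal to $\log q_e^2$ for $x$ near $I$ and $Y\le Y_0$, and put $\beta=\frac12j_x(x,0)$. The function $j$ and its derivatives are always evaluated at $(x,\sqrt\eps y)$. Now \eqref{decay} and \eqref{nondeg} hold for all $x\in\T$. The Prandtl equation holds for $x$ in an open interval $I_1\supset I$.

Let $\gamma=\frac12\min(\gamma_0,1)$ and $\rho(y)=\min(y,1)$. For functions of $y$, we write $\|w\|=\|e^{\gamma y}w\|_{L^2(\R_+)}$, and $L^2_\gamma$, $H^n_\gamma$ denote the spaces with this weight. The norms $\|\cdot\|_2$ and $\|\cdot\|_\infty$ carry no weight. A prime means $\p_y$. Constants implied by $\lesssim$ do not depend on $\eps$, $x$, or the frequency.

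We expand in Fourier series, $w=\sum_kw_k(y)e^{ikx}$, and set $\jk=1+|k|$ and
\begin{equation}\label{param}
\mu_k=\sqrt\eps|k|,\qquad \Lambda_k=\jk^{1/3}+\mu_k,\qquad \theta_k=\min(\jk^{1/3},\eps^{-1/4}).
\end{equation}
We allow $0\le\eps\le1$ and often drop the index. Since $\Lambda^2\ge\jk^{2/3}$ and $\Lambda^2\ge\jk^{1/2}\mu^{1/2}$,
\begin{equation}\label{loss}
|k|\le\theta\Lambda^2.
\end{equation}

For $\mu\ge0$, let $\phi=G_\mu w$ be the bounded solution of $\phi''-\mu^2\phi=w$, $\phi(0)=0$. Its slip velocity is
\[
B_\mu w:=\phi'(0)=-\int_0^\infty e^{-\mu y}w\,dy.
\]
Write $|\phi|_*=\|\phi\|_\infty+\|\phi'\|_2$. The kernel of $G_\mu$ is $-\frac12\int_{|y-z|}^{y+z}e^{-\mu t}dt$. Hence, uniformly in $\mu$,
\begin{equation}\label{Green}
\begin{gathered}
\|\phi\|_\infty+\|\mu\p_\mu\phi\|_\infty\lesssim\|\rho w\|,\qquad \|\phi'\|_\infty\lesssim\|w\|,\qquad \|\phi''\|_\infty\le2\|w\|_\infty,\\
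|\phi|_*\le\int_0^\infty(y^{1/2}+y)|w|\,dy.
\end{gathered}
\end{equation}
We abbreviate $G_k=G_{\mu_k}$ and $B_k=B_{\mu_k}$. On $\T\times\R_+$ we set $Gw=\sum_ke^{ikx}G_kw_k$.

\begin{definition}
Let $\cH^s=H^s(\T;L^2_\gamma)$. Define
\begin{align*}
&|||w|||_k:=\Lambda^2\|\rho w\|+\Lambda\|\rho w'\|+\Lambda^{3/2}\|w\|+\Lambda^{1/2}\|w'\|+\Lambda^{-1/2}\|w''\|,\\
&\|w\|_{\cX^s}^2:=\sum_k\theta_k^{-1}\jk^{2s}|||w_k|||_k^2 .
\end{align*}
The space $\cX^s$ consists of those $w$ with finite norm and $B_kw_k=0$ for every $k$.
\end{definition}

\subsection{Overview of Proof}

The unknown is $w=\Delta_\eps\phi$, where $\phi$ is the remainder in the stream function. The estimates of \cite{GI} divide the normal velocity by $U$. Here that quotient is singular on the line $y=y_c$, and the associated energy changes sign. We instead construct a right inverse of the linearized operator.

\step{Section \ref{sec.OS}: A fixed station.} Freezing $x$ and replacing $\p_x$ by $ik$ gives the Orr-Sommerfeld operator $\cO$ with zero wave speed. We invert it for large $|k|$, uniformly in $\mu$. For $\mu>0$, the condition $U_{yy}(y_c)\ne0$ excludes inviscid modes. For $\mu=0$ there is one such mode, $\phi=AU$, which displaces the layer. For small $\mu$, its amplitude $A$ appears in the pressure balance at the wall multiplied, to leading order, by
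\[
-c\,e^{\pm i\pi/3}|k|^{2/3}-ik\mu,\qquad c>0.
\]
This is the interaction between wall layer and outer flow found by Lighthill \cite{Li}. Its two terms cannot cancel, whatever the sign of the wall shear.

\step{Section \ref{sec.lin}: Variable coefficients.} An $x$-derivative of $\cO^{-1}$ costs only a factor $\theta_k\le\jk^{1/3}$. Thus $\cO^{-1}$ is the symbol of a parametrix, which handles all high frequencies. At the remaining frequencies we first solve a heat equation that captures the behavior as $y\to\infty$. What is left lies in a compact set, so it can be removed provided the linearized Prandtl operator has dense range on $I$. By duality, this means that no adjoint solution is supported in $I$. Above $y_c$ this follows from backward uniqueness on a half-line. Below $y_c$ it then follows from an energy estimate. This is why $L$ can be arbitrary.

\step{Section \ref{sec.NS}: The nonlinear problem.} The nonlinearity loses a factor $\theta^{3/2}\le\eps^{-3/8}$, while the first approximation has error $\eps^{1/2}$. A contraction argument therefore closes without higher order correctors.

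\subsection{Other Works}

The first justification of a steady expansion is due to Guo and Nguyen \cite{GN}, for a moving plate. For a motionless wall, \cite{GI} treats the Blasius layer, and G\'erard-Varet and Maekawa \cite{GM} treat forced shear layers; see also Chen, Wu and Zhang \cite{CWZ}. Gao and Zhang \cite{GZ1,GZ2} allow non-shear outer flows on short walls, and concave layers on walls of any length. Iyer and Masmoudi \cite{IM1} obtain validity for all $x$ near Blasius. Recent results concern axisymmetric flow \cite{GLMZ} and strong suction \cite{MWWWW}. Moving walls can produce closed streamlines or a change of direction in the outer flow \cite{FGLT,JT}. To our knowledge, no earlier validity theorem allows reversal inside a Prandtl layer on a motionless wall.

For the Prandtl equations alone, separation is studied in \cite{DM,SWZ,DGIM}. Regular solutions with reversed flow were computed by Catherall and Mangler \cite{CM}. Iyer and Masmoudi \cite{IM2} constructed solutions near the reversed Falkner-Skan profiles, and theirs is the closest work on the layers considered here. Dalibard, Marbach and Rax \cite{DMR} study related forward-backward problems. See \cite{Iyer} for a survey.

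Several of our tools are borrowed. The splitting of $\cO$ into Airy and Rayleigh parts is in the spirit of \cite{GGN,GM,CWZ}. The compactness proof of Lemma \ref{lem.Ray} is modeled on the limiting absorption argument of Wei, Zhang and Zhao \cite{WZZ}. Lemma \ref{lem.wall} uses the quotient identity of \cite{GI}. The parametrix is an elementary version of H\"ormander's \cite{Ho}, and deducing density from unique continuation is the Lax-Malgrange argument \cite{Lax}. Apart from textbook facts, the only result that we use without proof is the backward uniqueness theorem of Escauriaza, Seregin and \v Sver\'ak \cite{ESS}.

\section{$\cO^{-1}$ and Estimates at a Fixed Station}\label{sec.OS}

\subsection{Setup and Basic Inequalities}

In this section $x\in\T$ is fixed, $U=U(x,\cdot)$, and $\tau=U'(0)$. We treat $k$ and $\mu\ge0$ as independent parameters, with $\Lambda=\jk^{1/3}+\mu$, $G=G_\mu$ and $B=B_\mu$. Define
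\[
\cA w:=-w''+\mu^2w+ikUw,\qquad \cO w:=\cA w-ikU''Gw.
\]

\begin{proposition}\label{prop.OS}
There is $k_0>0$ with the following property. For $x\in\T$, $|k|\ge k_0$, $\mu\ge0$ and $f\in L^2_\gamma$, the problem $\cO w=f$, $Bw=0$ has a unique solution $w\in H^2_\gamma$, and
\[
|||w|||_k\lesssim\|f\|.
\]
\end{proposition}

By complex conjugation we may assume $k>0$. Throughout the section $k$ is large and $\delta:=k^{-1/3}$. We write $\cA^{-1}$ for the inverse of $\cA$ with the condition $w(0)=0$.

\begin{lemma}\label{lem.Airy}
The operator $\cA^{-1}:L^2_\gamma\to H^2_\gamma$ exists. If $w\in H^1_\gamma$, $w(0)=0$ and $\cA w=F+F_1'$, then
\begin{equation}\label{A1}
\Lambda^2\|w\|+\Lambda\|w'\|\lesssim\|F\|+\Lambda\|F_1\|.
\end{equation}
If $F_1=0$, then also
\begin{equation}\label{A2}
\|w''\|+k\|Uw\|+\delta^{-5/2}\int(1+y)|w|\lesssim\|F\|.
\end{equation}
\end{lemma}

\begin{proof}
Conjugation by $e^{\gamma y}$ adds terms of size $\|w'\|+\|w\|$ to $F$. These are absorbed for large $k$, so we may derive the $L^2$ bounds without the weight. Test the equation with $\bar w$ and take the real part. Then test with $U(U^2+\delta^2)^{-1/2}\bar w$ and take the imaginary part. With $E=\|F\|\|w\|+\|F_1\|(\|w'\|+\delta^{-1}\|w\|)$, this gives
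\[
\|w'\|^2+\mu^2\|w\|^2\le E,\qquad k\int\frac{U^2|w|^2}{\sqrt{U^2+\delta^2}}\lesssim E+\delta^{-1}\|w'\|\|w\|.
\]
The set $\{|U|<\delta\}$ consists of two intervals of length $O(\delta)$. Therefore
\[
\delta^{-2}\|w\|^2\lesssim k\int\frac{U^2|w|^2}{\sqrt{U^2+\delta^2}}+\|w'\|^2.
\]
Together these give $\Lambda^2\|w\|^2+\|w'\|^2\lesssim E$, and \eqref{A1} follows.

If $F_1=0$, the multiplier $U\bar w$ gives $k\|Uw\|^2\lesssim\|F\|\|Uw\|+\|w'\|\|w\|$. Hence $k\|Uw\|\lesssim\|F\|$, and the equation bounds $w''$. Splitting at $|U|=\delta$, we find $\int(1+y)|w|\lesssim\delta^{1/2}\|w\|+\delta^{-1/2}\|Uw\|$ in the weighted norms. This completes \eqref{A2}. Existence holds for large $\mu$ by Lax-Milgram, and then for all $\mu$ by the method of continuity.
\end{proof}

A source with one derivative gives better bounds near the zeros of $U$.

\begin{lemma}\label{lem.reg}
Let $\mu\le\delta^{-1}$, $h\in H^1_\gamma$, $h(0)=0$, and $w=ik\cA^{-1}h$. Then
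\begin{equation}\label{R1}
\|Uw\|+\delta^3\|w''\|\lesssim\|h\|,\qquad \delta^{1/2}\|w\|+\delta^{3/2}\|w'\|\lesssim\|h\|_{H^1_\gamma}.
\end{equation}
If $|\varphi|+\rho|\varphi'|\lesssim1$, in particular if $\varphi=e^{-\mu y}$, then
\begin{equation}\label{R2}
\Big|\int w\varphi\Big|\lesssim\|h\|_{H^1_\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound is contained in \eqref{A2}. Normalize $\|h\|_{H^1_\gamma}=1$ and put $\sigma=U/(U^2+\delta^2)$. The function $v=\sigma h$ satisfies $\|v\|\lesssim\delta^{-1/2}$ and $\|v'\|\lesssim\delta^{-3/2}$. Also
\[
\cA(w-v)=\Big[\frac{ik\delta^2h}{U^2+\delta^2}-\mu^2v\Big]+(v')'.
\]
The bracket has norm $O(\delta^{-5/2})$, so \eqref{A1} gives the second bound in \eqref{R1}.

Testing the equation with $\sigma\varphi$ gives
\begin{equation}\label{pv}
\int w\varphi=\int h\varphi\sigma+\int\frac{\delta^2w\varphi}{U^2+\delta^2}+\frac ik\int\big(w'(\sigma\varphi)'+\mu^2w\sigma\varphi\big).
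\end{equation}
The last two terms are bounded by \eqref{R1}, because $\|(\sigma\varphi)'\|_2\lesssim\delta^{-3/2}$. For the first, $|h|\lesssim y^{1/2}$ near the wall, and $h\varphi$ is bounded in $C^{1/2}$ near $y_c$. Moreover, the integral of $\sigma$ against a smooth cutoff at $y_c$ is bounded, since $2U'\sigma=\p_y\log(U^2+\delta^2)$.
\end{proof}

The no-slip condition is enforced by a wall layer. Put $\kappa=\mu/\Lambda$ and $\lambda=k\tau/\Lambda^3$. The pair $(\kappa,\lambda)$ stays in a compact set that does not contain $(0,0)$. Let $\cW$ be the decaying solution of
\[
-\cW''+\kappa^2\cW+i\lambda z\cW=0\quad(z>0),\qquad \cW(0)=1.
\]
After multiplication by one of $e^{\pm i\pi/4}$, the form of this operator is uniformly coercive on $H^1_0$. It remains so after conjugation by $e^{cz}$ for small $c>0$. Thus $\cW$ exists, is unique, and depends continuously on $(\kappa,\lambda)$. Together with its derivatives, it decays exponentially, uniformly in these parameters. Define
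\[
w^b(y):=\Lambda\cW(\Lambda y),\qquad \fm:=-Bw^b=\int_0^\infty e^{-\kappa z}\cW\,dz.
\]

\begin{lemma}\label{lem.wall}
We have
\[
|||w^b|||_k\lesssim\Lambda^2,\qquad \|\cA w^b\|\lesssim\Lambda^{3/2},\qquad |Gw^b|_*\lesssim\Lambda^{-1/2},\qquad |\fm|\gtrsim1.
\]
If $\kappa$ is small enough, then $|\operatorname{Re}(\cW'(0)/\fm)|\gtrsim1$.
\end{lemma}

\begin{proof}
The first three bounds follow from scaling, \eqref{Green}, and the identity $\cA w^b=ik(U-\tau y)w^b$.

If $\kappa=0$, then $\cW=\mathrm{Ai}(\alpha z)/\mathrm{Ai}(0)$ with $\alpha=|\lambda|^{1/3}e^{\pm i\pi/6}$. Since $\int_0^\infty\mathrm{Ai}=\frac13$, we get $\fm\ne0$ and $\cW'(0)/\fm=3\alpha^2\mathrm{Ai}'(0)$. This number has nonzero real part.

By compactness it remains to show that $\fm\ne0$ when $\kappa>0$. Suppose $\fm=0$. Then $\varphi=G_\kappa\cW$ decays exponentially, $\varphi(0)=\varphi'(0)=0$, and
\[
(\p_z^2-\kappa^2)^2\varphi=i\lambda z(\p_z^2-\kappa^2)\varphi.
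\]
Test with $\bar q$, where $q=\varphi/z$. The right side becomes purely imaginary, and the real part is
\[
\int z\big(|q''|^2+2\kappa^2|q'|^2+\kappa^4|q|^2\big)+|q'(0)|^2=0.
\]
Thus $\cW=0$, a contradiction.
\end{proof}

\subsection{Rayleigh Estimates}

Fix $y_*$ such that $U(x,y)\ge\frac12$ for all $x$ and all $y\ge y_*$.

\begin{lemma}\label{lem.Ray}
Let $\mu\le\delta^{-1}$, $g\in H^1_\gamma$ and $g(0)=0$. Suppose that $w=ik\cA^{-1}(U''\phi+g)$, where $\phi=Gw$. For large $k$,
\begin{equation}\label{Ray1}
|\phi|_*\lesssim\|g\|_{H^1_\gamma}+|\phi(y_*)|.
\end{equation}
If $\mu\ge\mu_0>0$ and $k$ is large depending on $\mu_0$, then $|\phi|_*\le C(\mu_0)\|g\|_{H^1_\gamma}$.
\end{lemma}

\begin{proof}
If either claim fails, there are sequences $k_n\to\infty$, $x_n\to x$ and $\mu_n\to\mu\in[0,\infty]$ with
\[
|\phi_n|_*=1,\qquad \|g_n\|_{H^1_\gamma}\to0,\qquad \phi_n(y_*)\to0\ \text{ if }\mu=0.
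\]
We suppress the index on $U$, $y_c$, $k$ and $\delta$. The functions $h_n=U''\phi_n+g_n$ are bounded in $H^1_\gamma$, so Lemma \ref{lem.reg} applies to $w_n$. Along a subsequence, $\phi_n\to\phi$ locally uniformly. Let $\eta\ge0$ be a cutoff that equals $1$ near $y_c$ and is supported in an interval of $(0,\infty)$ on which $U''\ne0$.

\step{Step 1: It suffices to prove $\phi=0$.} We have
\[
\|\phi_n'\|_2^2+\mu_n^2\|\phi_n\|_2^2=-\int w_n\bar\phi_n.
\]
Split $\phi_n$ into $\phi_n-\phi_n(y_c)\eta$ and $\phi_n(y_c)\eta$. The first part vanishes at both zeros of $U$, so Hardy's inequality applies to its quotient by $U$. For the second part use \eqref{R2}. This gives
\begin{equation}\label{Ray2}
\|\phi_n'\|_2^2+\mu_n^2\|\phi_n\|_2^2\lesssim\|h_n\|+|\phi_n(y_c)|.
\end{equation}
For $y\ge y_*$, the Green function of $(y_*,\infty)$ gives $|\phi_n(y)|\lesssim|\phi_n(y_*)|+\|Uw_n\|$. If $\phi=0$, then $\|h_n\|\to0$. Hence $|\phi_n|_*\to0$, a contradiction.

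By \eqref{Ray2}, $\phi=0$ when $\mu=\infty$. From now on $\mu<\infty$.

\step{Step 2: $\phi(y_c)=0$.} Away from the zeros of $U$, the convergence $\phi_n\to\phi$ holds in $C^1_{loc}$, and
\begin{equation}\label{Rayleigh}
U(\phi''-\mu^2\phi)=U''\phi.
\end{equation}
The limit is bounded, $\phi'\in L^2$, $\phi(0)=0$, and $\phi'\to0$ at infinity. The Wronskian $\operatorname{Im}(\phi\bar\phi')$ is constant on each side of $y_c$. The conditions at $0$ and $\infty$ make both constants zero.

Test $\cA w_n=ikh_n$ with $\eta\bar w_n/(kU'')$ and take the real part. By \eqref{R1}, the terms $k^{-1}\|w_n\|\|w_n'\|$ and $k^{-1}\|w_n\|^2$ tend to zero. The term with $g_n$ tends to zero after we write $w_n=\phi_n''-\mu_n^2\phi_n$ and integrate by parts. Thus
\[
\delta^3\int\frac{\eta}{U''}|w_n'|^2=\operatorname{Re}\Big(i\int\eta\phi_n\bar w_n\Big)+o(1)=\operatorname{Im}\int\eta'\phi_n\bar\phi_n'+o(1)\longrightarrow0.
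\]
Put $W_n(z)=\delta w_n(y_c+\delta z)$, extended by zero. These functions are bounded in $L^2(\R)$ by \eqref{R1}, and we have just shown that $W_n'\to0$ in $L^2_{loc}$. Hence $W_n\rightharpoonup0$ in $L^2(\R)$. They satisfy
\[
-W_n''+\delta^2\mu_n^2W_n+i\delta^{-1}U(y_c+\delta z)W_n=ih_n(y_c+\delta z).
\]
In the limit we obtain $U''(y_c)\phi(y_c)=0$.

\step{Step 3: Conclusion.} By Hardy's inequality and \eqref{Rayleigh}, $\phi$ is $H^2$ up to the finite endpoints of each component of $\{U\ne0\}$. So $q=\phi/U$ is bounded. It solves $(U^2q')'=\mu^2U^2q$, and $U^2q'=U\phi'-U'\phi$ vanishes at all the endpoints. Therefore
\[
\int U^2\big(|q'|^2+\mu^2|q|^2\big)=0
\]
on each component. If $\mu>0$, then $\phi=0$.

If $\mu=0$, then $q$ is constant on each component. It vanishes above $y_c$, since $\phi(y_*)=0$. Apply \eqref{pv} with a test function $\varphi$ supported where $\eta=1$. The last two terms tend to zero by Step 2. The first tends to $\int\varphi U''\phi/U$, because $h_n$ is bounded in $C^{1/2}$ and $h_n(y_c)\to0$. Thus $\phi''\in L^2$ across $y_c$, and $\phi'$ is continuous there. So the two constants agree, and $\phi=0$.
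\end{proof}

\subsection{Existence and Uniqueness}

\begin{proof}[Proof of Proposition \ref{prop.OS}]
The map $w\mapsto(\cO w,Bw)$ from $H^2_\gamma$ to $L^2_\gamma\times\mathbb C$ is a compact perturbation of the isomorphism $w\mapsto(\cA w,w(0))$. It is therefore enough to prove the estimate. Let $\cO w=f$, $Bw=0$ and $\phi=Gw$.

\step{Step 1: The case $\mu\ge\delta^{-1}$.} Write $w=bw^b+w^0$ with $b=w(0)/\Lambda$. Then $w^0=\cA^{-1}F$, where $F=f+ikU''\phi-b\cA w^b$. Here $\Lambda\sim\mu$, $k\le\Lambda^3$, and $\|\phi\|_2\le\mu^{-2}\|w\|$. Hence
\[
\|F\|\lesssim\|f\|+\Lambda^{-1}\|F\|+\Lambda^{3/2}|b|.
\]
The condition $Bw=0$ gives $|b|\lesssim|Bw^0|\lesssim\mu^{-1/2}\|w^0\|\lesssim\Lambda^{-5/2}\|F\|$. Thus $|||w|||_k\lesssim\|F\|+\Lambda^2|b|\lesssim\|f\|$.

\step{Step 2: Decomposition for $\mu\le\delta^{-1}$.} Now $\Lambda\sim\delta^{-1}$. Define the displacement mode and its vorticity by
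\[
\Phi=Ue^{-\mu y},\qquad w_\Phi=\Phi''-\mu^2\Phi=(U''-2\mu U')e^{-\mu y}.
\]
Then $Gw_\Phi=\Phi$ and $Bw_\Phi=\tau$. Let $\mu_0\in(0,1)$ be a constant, to be fixed in Step 3. Put $A=\phi(y_*)/\Phi(y_*)$ if $\mu<\mu_0$, and $A=0$ otherwise. Let $\tilde\phi=\phi-A\Phi$ and $b=(w-Aw_\Phi)(0)/\Lambda$. Then
\begin{equation}\label{split}
\begin{aligned}
w&=Aw_\Phi+bw^b+w^0+w^1,\\
w^0&=\cA^{-1}F,& F&=f+A(w_\Phi''-\mu^2w_\Phi)-b\cA w^b,\\
w^1&=ik\cA^{-1}h,& h&=U''\tilde\phi+2\mu AUU'e^{-\mu y}.
\end{aligned}
\end{equation}
All errors will be measured by
\[
\fe:=\delta^{5/2}\|f\|+(\mu+\delta^{1/2})|A|+\delta^{1/2}|b|.
\]
By \eqref{Green}, \eqref{A2} and Lemma \ref{lem.wall},
\[
\delta^{5/2}\|F\|+|Bw^0|+|G(bw^b+w^0)|_*\lesssim\fe.
\]
Apply Lemma \ref{lem.Ray} to $w^1$, with $g=U''G(bw^b+w^0)+2\mu AUU'e^{-\mu y}$. When $\mu<\mu_0$ we use \eqref{Ray1} and $\tilde\phi(y_*)=0$, so in that case the constants do not depend on $\mu_0$. Together with Lemma \ref{lem.reg}, this gives
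\begin{equation}\label{w1}
|\tilde\phi|_*+\delta^{1/2}\|w^1\|+\delta^{3/2}\|\p_yw^1\|+\delta^3\|\p_y^2w^1\|+|Bw^1|\lesssim\fe.
\end{equation}
Inserting these bounds into \eqref{split} and using $Bw=0$, we obtain
\begin{equation}\label{slip}
|||w|||_k\lesssim\delta^{-5/2}\fe,\qquad |b\fm-A\tau|\lesssim\fe.
\end{equation}
The second inequality lets us absorb the term $\delta^{1/2}|b|$ in $\fe$:
\begin{equation}\label{e}
\fe\lesssim\delta^{5/2}\|f\|+(\mu+\delta^{1/2})|A|.
\end{equation}
If $\mu\ge\mu_0$, then $A=0$ and the estimate follows.

\step{Step 3: The pressure balance for $\mu<\mu_0$.} Integrate $\cO w=f$ against $e^{-\mu y}$. Since $\int\Phi w=\int w_\Phi\phi$, we get
\begin{equation}\label{balance}
w'(0)+\mu w(0)-2ik\mu\int U'e^{-\mu y}\phi=\int e^{-\mu y}f.
\end{equation}
The trace inequality $|v'(0)|^2\le2\|v'\|\|v''\|$ gives $|\p_yw^0(0)|\lesssim\delta^{-2}\fe$ and $|\p_yw^1(0)|\lesssim\delta^{-9/4}\fe$. Hence, by \eqref{split}, \eqref{w1} and \eqref{slip},
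\begin{align*}
w'(0)+\mu w(0)&=A\Lambda^2\tau\,\cW'(0)/\fm+O(\delta^{-9/4}\fe),\\
2\int U'e^{-\mu y}\phi&=A(1+O(\mu))+O(\fe)=A+O(\fe).
\end{align*}
Here $\kappa\le\delta$, so Lemma \ref{lem.wall} shows that
\[
\big|\Lambda^2\tau\,\cW'(0)/\fm-ik\mu\big|\gtrsim\delta^{-2}+k\mu.
\]
Therefore \eqref{balance} and \eqref{e} give
\begin{align*}
(\delta^{-2}+k\mu)|A|&\lesssim\|f\|+(\delta^{-9/4}+k\mu)\fe\\
&\lesssim(1+\delta^{-1/2}\mu)\|f\|+(\delta^{1/4}+\mu_0)(\delta^{-2}+k\mu)|A|.
\end{align*}
Fix $\mu_0$ so small that the last term is absorbed for large $k$. Then $|A|\lesssim\delta^2\|f\|$ and $\mu|A|\lesssim\delta^{5/2}\|f\|$. So $\fe\lesssim\delta^{5/2}\|f\|$, and \eqref{slip} completes the proof.
\end{proof}

\section{Solvability of the Linearized Equations}\label{sec.lin}

Let $d(x)=\int_0^\infty(1-U)\,dy$, and let $D(x,Y)$ be its bounded harmonic extension to $\T\times\R_+$. The approximate stream function is
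\[
\Psi^\eps:=\Psi+d(x)-D(x,\sqrt\eps y)+\sqrt\eps\,D_Y(x,0)\,ye^{-y}.
\]
It satisfies $\Psi^\eps=\Psi^\eps_y=0$ at $y=0$. Put $V^\eps=-\Psi^\eps_x$, $W^\eps=\Delta_\eps\Psi^\eps$ and $\gamma'=\frac32\gamma$. The function $\Psi+d-y$ decays exponentially, and $\Delta_\eps$ annihilates $D(x,\sqrt\eps y)$. Hence, for all $m,n$,
\begin{equation}\label{app}
\begin{aligned}
&|\p_x^m(\Psi^\eps_y-U)|\lesssim\sqrt\eps\rho,&&|\p_x^m(V^\eps-V)|\lesssim\sqrt\eps\,y,\\
&|\p_x^mV^\eps|\lesssim\rho,&&|\p_x^m\p_y^n(W^\eps-U_y)|\lesssim\sqrt\eps\,e^{-\gamma'y}.
\end{aligned}
\end{equation}
With $\phi=Gw$, the main part of the linearization of \eqref{vort} is
\begin{equation}\label{L}
\cL_\eps w:=Uw_x-U_{yy}\phi_x-\Delta_\eps w+V^\eps w_y+j_xUw+(U_{xy}+2\beta U_y)\phi_y.
\end{equation}
It is continuous from $\cX^s$ to $\cH^{s-2}$. This section proves the following.

\begin{proposition}\label{prop.lin}
Let $s\ge3$ be an integer. For small $\eps>0$ there is a linear map $\mathcal S:\cH^s\to\cX^s$, bounded uniformly in $\eps$, such that $\cL_\eps\mathcal Sf=f$ on $I\times\R_+$.
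\end{proposition}

To restore the no-slip condition we use the operator
\[
\Pi w:=\sum_ke^{ikx}\big(w_k+(B_kw_k)e_k\big),\qquad e_k:=(\Lambda_k+\mu_k)e^{-\Lambda_ky}.
\]
Since $B_ke_k=-1$, every mode of $\Pi w$ has zero slip.

\subsection{High Frequency Estimates}

Let $R(x,k)$ be the solution operator of Proposition \ref{prop.OS}, with $\mu=\mu_k$. For $f$ with frequencies $|k|\ge k_0$, define
\[
\mathcal Pf:=\sum_k\Pi\big(e^{ikx}R(x,k)f_k\big).
\]

\begin{lemma}\label{lem.par}
For every $s\in\R$ and $0\le\eps\le1$,
\[
\|\mathcal Pf\|_{\cX^s}\lesssim\|f\|_{\cH^s},\qquad \|\cL_\eps\mathcal Pf-f\|_{\cH^s}\lesssim\|f\|_{\cH^{s-1/6}}+\eps^{1/8}\|f\|_{\cH^s}.
\]
\end{lemma}

\begin{proof}
We may assume that $f$ has finitely many modes.

\step{Step 1: Symbol bounds.} For $n\ge1$ we have $|\p_x^nU|\lesssim\rho$. By \eqref{Green} and \eqref{loss},
\[
\|(\p_x^n\cO)w\|\lesssim|k|\|\rho w\|\le\theta\,|||w|||_k.
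\]
The constraint $B_kw=0$ does not depend on $x$. Let $r(x)=R(x,k)f_k$. Differentiating $\cO r=f_k$ gives $|||\p_x^nr|||_k\le C_n\theta^n\|f_k\|$. Expand $r=\sum_mr_me^{imx}$ and put $\varpi=\varpi_{k,m}=1+|m|/\theta_k$. Parseval's identity gives
\begin{equation}\label{symb}
\sum_m\varpi^{2n}|||r_m|||_k^2\le C_n\|f_k\|^2\qquad\text{for all }n.
\end{equation}
If $|m|\le|k|/2$, the parameters \eqref{param} at $k+m$ and at $k$ are comparable. If $|m|>|k|/2$, then $\jk+\langle m\rangle\lesssim\varpi^{3/2}$, so polynomial factors in $k$ and $m$ are bounded by powers of $\varpi$. It is thus enough to check the estimates of the next two steps for $|m|\le|k|/2$. Below, $N$ denotes a fixed exponent, and
\[
\eta_k:=\jk^{-1/3}+\eps^{1/4},\qquad\text{so that}\qquad \Lambda^{-1}+\theta\Lambda^{-2}+\theta\Lambda/|k|\lesssim\eta_k.
\]

\step{Step 2: The slip correction.} Since $B_kr_m=0$,
\[
\Pi(e^{ikx}r)=\sum_me^{i(k+m)x}(r_m+b_me_{k+m}),\qquad b_m=(B_{k+m}-B_k)r_m.
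\]
For $|m|\le|k|/2$,
\[
|b_m|\le\sqrt\eps|m|\int ye^{-\mu y/2}|r_m|\lesssim\frac{\sqrt\eps|m|}{(1+\mu)^{1/2}}\|\rho r_m\|\lesssim\frac{|m|}{|k|}\Lambda^{-3/2}|||r_m|||_k.
\]
Hence, for all $m$,
\begin{equation}\label{bm}
\Lambda_{k+m}^{5/2}|b_m|\lesssim\eta_k\varpi^N|||r_m|||_k.
\end{equation}
By scaling, $|||e_l|||_l\lesssim\Lambda_l^2$, and
\begin{equation}\label{el}
|l|\|\rho e_l\|+\|e_l\|_{H^2_\gamma}+\mu_l^2\|e_l\|\lesssim\Lambda_l^{5/2}.
\end{equation}

\step{Step 3: The error symbol.} Define $a^k$ by $\cL_\eps\Pi(e^{ikx}r)=e^{ikx}(f_k+a^k)$. We claim that its Fourier coefficients satisfy
\begin{equation}\label{err}
\sum_m\varpi^{2n}\|a^k_m\|^2\le C_n\eta_k^2\|f_k\|^2\qquad\text{for all }n.
\end{equation}
Bounds of this form are preserved under multiplication by functions with bounded $x$-derivatives, such as $U/\rho$ and $V^\eps/\rho$. So the terms containing $b_m$ satisfy \eqref{err}, by \eqref{Green} and \eqref{symb}--\eqref{el}. The other terms of $a^k$ are
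\begin{align*}
&Ur_x-\eps(2ikr_x+r_{xx})-iU_{yy}\sum_me^{imx}\big[(k+m)G_{k+m}-kG_k\big]r_m\\
&\qquad+V^\eps r_y+j_xUr+(U_{xy}+2\beta U_y)\sum_me^{imx}\p_yG_{k+m}r_m.
\end{align*}
By \eqref{Green}, the summand in the first line is bounded by $C|m|\|\rho r_m\|$. Relative to \eqref{symb}, the six terms therefore carry the factors
\[
\theta\Lambda^{-2},\quad \eps|k|\theta\Lambda^{-3/2}\le\theta\Lambda^{1/2}/|k|,\quad \theta\Lambda^{-2},\quad \Lambda^{-1},\quad \Lambda^{-3/2},\quad \Lambda^{-3/2}.
\]
Each is $O(\eta_k)$, which proves \eqref{err}.

\step{Step 4: Summation.} For each $l$ we have $\sum_k\theta_k^{-1}\varpi_{k,l-k}^{-2}\lesssim1$. Thus, by the Cauchy-Schwarz inequality, in any norm,
\[
\Big|\sum_kp_k\Big|^2\lesssim\sum_k\theta_k\varpi_{k,l-k}^2|p_k|^2.
\]
Apply this to the $l$th mode of $\sum_ke^{ikx}a^k$, and use $\langle l\rangle^s\lesssim\jk^s\varpi^N$. By \eqref{err},
\[
\|\cL_\eps\mathcal Pf-f\|_{\cH^s}^2\lesssim\sum_k\theta_k\eta_k^2\jk^{2s}\|f_k\|^2,\qquad \theta_k^{1/2}\eta_k\le\jk^{-1/6}+\eps^{1/8}.
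\]
The same argument applies to $\mathcal Pf$, since $|||r_m+b_me_{k+m}|||_{k+m}\lesssim\varpi^N|||r_m|||_k$. There the factor $\theta_k$ is cancelled by the weight in the norm of $\cX^s$.
\end{proof}

\subsection{The Adjoint Prandtl Equation}

We use the following result, stated here for smooth functions.

\begin{theorem}[{\cite[Theorem 5.1]{ESS}}]\label{thm.ESS}
Let $z(\xi,t)$ be smooth for $\xi$ in a closed half-space and $0\le t\le T$. Suppose that
\[
|z_t+\Delta z|\le C(|z|+|\nabla z|),\qquad |z|\le Ce^{C|\xi|^2},\qquad z(\cdot,0)=0.
\]
Then $z\equiv0$.
\end{theorem}

No condition is imposed on the boundary of the half-space. Define
\[
\mathcal D:=\{w\in C^\infty(\T;H^2_\gamma):\textstyle\int_0^\infty w\,dy=0\},\qquad \mathcal Z:=\{f\in\cH^s:f=0\text{ on }I\times\R_+\}.
\]

\begin{lemma}\label{lem.dense}
The space $\cL_0\mathcal D+\mathcal Z$ is dense in $\cH^s$.
\end{lemma}

\begin{proof}
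Let $\Theta\in H^{-s}(\T;L^2_{-\gamma})$ annihilate this space. Then $\Theta$ is supported in $I\times[0,\infty)$. Since $\cL_0$ is real, we may assume that $\Theta$ is real. We must show that $\Theta=0$.

\step{Step 1: Regularity.} Let $f$ have finitely many modes, all with $|k|\ge k_0$. For $\eps=0$ we have $\mathcal Pf\in\mathcal D$, so
\[
\langle\Theta,f\rangle=-\langle\Theta,\cL_0\mathcal Pf-f\rangle.
\]
By Lemma \ref{lem.par}, $\Theta$ gains $\frac16$ of a derivative in $x$. Iterating, we get $\Theta\in C^\infty(\T;L^2_{-\gamma})$.

For $w=\phi_{yy}$ we have $\cL_0w=\p_y\mathcal M\phi$, where
\[
\mathcal M\phi:=U\phi_{xy}+U_x\phi_y+V\phi_{yy}-U_y\phi_x+2\beta U\phi_y-\phi_{yyy}.
\]
Test with $\phi$ compactly supported in $y>0$. This expresses $\p_y^4\Theta$ through lower $y$-derivatives of $\Theta$ and $\Theta_x$, with smooth bounded coefficients. Hence $\Theta$ is smooth up to $y=0$, and all its derivatives are $O(e^{\gamma y})$. The values of $\phi_{yy}$ and $\phi_{yyy}$ at the wall are unconstrained, so integration by parts gives $\Theta=\Theta_y=0$ there.

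\step{Step 2: Reduction to second order.} Let $z=\Theta_y$. Differentiating \eqref{Pr} in $y$ shows that $\mathcal M(a(x)U)=0$ on $I_1\times\R_+$ for every function $a(x)$. For $r\in C_c^\infty(I_1\times(0,\infty))$, take $\phi=U\int_0^yr$. Then $\phi_{yy}\in\mathcal D$, and
\[
\mathcal M\phi=U^2r_x+(2UU_x+2VU_y+2\beta U^2-3U_{yy})r+(VU-3U_y)r_y-Ur_{yy}.
\]
We have $\iint z\,\mathcal M\phi=0$ for all such $r$. Integrating by parts and using \eqref{Pr} once more, we obtain
\begin{equation}\label{adj}
U^2z_x+UVz_y+Uz_{yy}-U_yz_y=\beta(1+U^2)z\qquad\text{on }I_1\times\R_+.
\end{equation}
Recall that $z=0$ for $x\le0$.

\step{Step 3: Above the line of reversal.} Fix $c>0$. In the region $y\ge y_c(x)+c$, the function $U$ is bounded below. Use the variable $\xi=\int_{y_c+c}^y\sqrt U$ there. Then \eqref{adj} gives $|z_x+z_{\xi\xi}|\le C(|z|+|z_\xi|)$ for $\xi\ge0$, and $z$ grows at most exponentially. By Theorem \ref{thm.ESS}, $z=0$ in this region. Since $c$ is arbitrary, $z=0$ for $y\ge y_c(x)$.

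\step{Step 4: Below the line of reversal.} Now $z$ vanishes to infinite order at $y_c$. At the wall $z=0$, and \eqref{adj} gives $z_y=0$ because $U_y(x,0)\ne0$. We may therefore multiply \eqref{adj} by $z/U^2$ and integrate over $(0,y_c)$, where $U<0$:
\[
\frac12\frac d{dx}\int z^2+\int\frac{z_y^2}{|U|}=\int\beta(1+U^2)\frac{z^2}{U^2}-\int\frac VUzz_y\le\frac12\int\frac{z_y^2}{|U|}+C\int\frac{z^2}{U^2}.
\]
Hardy's inequality gives $\int z^2/|U|^3\lesssim\int z_y^2/|U|$. Also $U^{-2}\le c|U|^{-3}+c^{-2}$ for every $c>0$. Hence $\frac d{dx}\int z^2\le C\int z^2$, and $z=0$. Since $\Theta$ vanishes at the wall, $\Theta=0$.
\end{proof}

\subsection{Construction of the Right Inverse}

\begin{proof}[Proof of Proposition \ref{prop.lin}]
Let $\mathsf P$ be the orthogonal projection of $\cH^s$ onto $\mathcal Z^\perp$. It suffices to find a uniformly bounded linear map $\mathcal S':\cH^s\to\cX^s$ with
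\begin{equation}\label{goal}
\|\mathsf P(\cL_\eps\mathcal S'f-f)\|_{\cH^s}\le\tfrac12\|f\|_{\cH^s}.
\end{equation}
Indeed, $\mathsf P\cL_\eps\mathcal S'$ is then invertible on $\mathcal Z^\perp$, and we take $\mathcal S=\mathcal S'(\mathsf P\cL_\eps\mathcal S')^{-1}\mathsf P$.

Let $\|f\|_{\cH^s}\le1$. Write $f=f^{hi}+f^{lo}$, where $f^{hi}$ contains the frequencies $|k|\ge K$. By Lemma \ref{lem.par}, we can fix $K\ge k_0$ so that $\|\cL_\eps\mathcal Pf^{hi}-f^{hi}\|_{\cH^s}\le\frac18$ for small $\eps$. Constants may now depend on $K$.

\step{Step 1: Reduction to a compact set.} Take $\chi\in C_c^\infty(I_1)$ with $\chi=1$ near $I$. On $I_1\times\R_+$, solve
\[
v_x+V^\eps v_y+j_xUv-v_{yy}=\chi f^{lo},\qquad v|_{y=0}=0,
\]
with $v=0$ at the left endpoint of $I_1$. All $x$-derivatives of the coefficients are uniformly bounded, and those of the source are bounded in $\cH^0$. The energy estimate for the heat equation with weight $e^{\gamma y}$ therefore bounds $\chi v$ in $H^n(\T;H^2_\gamma)$ for every $n$, uniformly in $\eps$. In particular $\Pi(\chi v)$ is bounded in $\cX^s$.

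Put $\phi=G(\chi v)$. On $I\times\R_+$ we have
\[
\cL_\eps\Pi(\chi v)=f^{lo}-\eps\p_x^2(\chi v)+h,
\]
where
\[
h:=(U-1)(\chi v)_x-U_{yy}\phi_x+(U_{xy}+2\beta U_y)\phi_y+\cL_\eps(\Pi-1)(\chi v).
\]
The function $h$ depends linearly on $f$. By \eqref{decay}, \eqref{Green} and the form of $e_k$, it is bounded in $H^{s+1}(\T;H^1_{\gamma'})$. Since $\gamma'>\gamma$, it lies in a compact subset of $\cH^s$ that does not depend on $\eps$ or $f$.

\step{Step 2: A finite rank correction.} Choose an orthonormal family $h_1,\dots,h_J$ in $\cH^s$ whose span is within $\frac18$ of every point of this compact set. By Lemma \ref{lem.dense}, we can choose $w_i\in\mathcal D$, independent of $\eps$, such that
\[
\sum_i|(h,h_i)|\,\|\mathsf P(\cL_0w_i-h_i)\|_{\cH^s}\le\tfrac18
\]
for every $h$ in the compact set. The functions $\Pi w_i$ are bounded in $\cX^s$. The slip of the $k$th mode of $w_i$ is at most $C\mu_k\|(w_i)_k\|$. So \eqref{app} and dominated convergence give $\cL_\eps\Pi w_i\to\cL_0w_i$ in $\cH^s$ as $\eps\to0$. Hence
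\[
\mathcal S'f:=\mathcal Pf^{hi}+\Pi(\chi v)-\sum_i(h,h_i)\Pi w_i
\]
satisfies \eqref{goal} for small $\eps$.
\end{proof}

\section{Solution to NS}\label{sec.NS}

Fix $s=M+3$. All functions are now real, and we replace $\mathcal Sf$ by its real part. Define
\begin{align*}
\mathcal Q(\psi,w)&:=\psi_y(w_x+j_xw)-\psi_x(w_y+\sqrt\eps j_Yw),\\
\mathcal Kw&:=2j_Yw_y+2\sqrt\eps j_xw_x+\sqrt\eps(j_{xx}+j_{YY}+j_x^2+j_Y^2)w.
\end{align*}
After division by $q_e^2=e^j$, the equation in \eqref{vort} reads $\mathcal F(\psi)=0$, where
\[
\mathcal F(\psi):=\mathcal Q(\psi,\Delta_\eps\psi)-\Delta_\eps^2\psi-\sqrt\eps\,\mathcal K\Delta_\eps\psi.
\]
We seek $\psi=\Psi^\eps+\phi$ with $\phi=Gw$ and $w\in\cX^s$. The no-slip condition then holds, and
\begin{equation}\label{expand}
\mathcal F(\Psi^\eps+\phi)=\mathcal F_0+\mathcal R+\cL_\eps w+\mathcal Ew+\mathcal Q(Gw,w).
\end{equation}
Here $\mathcal F_0=UU_{xy}+VU_{yy}+2\beta UU_y-U_{yyy}$, which vanishes on $I\times\R_+$ by \eqref{Pr}. The residual is $\mathcal R=\mathcal F(\Psi^\eps)-\mathcal F_0$, and
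\begin{align*}
\mathcal Ew={}&(\Psi^\eps_y-U)(w_x+j_xw)+\sqrt\eps V^\eps j_Yw-\sqrt\eps\,\mathcal Kw\\
&+(W^\eps_x+j_xW^\eps-U_{xy}-2\beta U_y)\phi_y-(W^\eps_y-U_{yy}+\sqrt\eps j_YW^\eps)\phi_x.
\end{align*}

\begin{lemma}\label{lem.nl}
For $w,\tilde w\in\cX^s$,
\begin{gather*}
\|\mathcal R\|_{\cH^s}\lesssim\sqrt\eps,\qquad \|\mathcal Ew\|_{\cH^s}\lesssim\eps^{1/8}\|w\|_{\cX^s},\\
\|\mathcal Q(Gw,\tilde w)\|_{\cH^s}\lesssim\eps^{-3/8}\|w\|_{\cX^s}\|\tilde w\|_{\cX^s}.
\end{gather*}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{app} and $|\p_x^m(j_x-2\beta)|\lesssim\sqrt\eps\,y$. For the others, put
\[
n_k(w)=\jk\|\rho w_k\|+(1+\mu_k)\|w_k\|+\|w_k'\|,\qquad \|w\|_{\cY^s}^2=\sum_k\jk^{2s}n_k(w)^2.
\]
By \eqref{loss}, $n_k(w)\lesssim\theta_k|||w_k|||_k$. Since $\theta_k^{3/2}\le\min(\eps^{-3/8},\jk^{1/2})$,
\begin{equation}\label{XY}
\|w\|_{\cY^s}\lesssim\eps^{-3/8}\|w\|_{\cX^s},\qquad \|w\|_{\cY^{s-1/2}}\lesssim\|w\|_{\cX^s}.
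\end{equation}
By \eqref{Green} and the condition $\phi_k'(0)=0$,
\begin{equation}\label{point}
\jk\|\phi_k\|_\infty+\|\phi_k'/\rho\|_\infty+\|\phi_k''\|_\infty\lesssim n_k(w).
\end{equation}
Thus \eqref{app} gives $\|\mathcal Ew\|_{\cH^s}\lesssim\sqrt\eps\|w\|_{\cY^s}$. Also by \eqref{point}, the product of the modes $k$ and $l$ in $\mathcal Q(Gw,\tilde w)$ has norm at most $Cn_k(w)n_l(\tilde w)$. Young's inequality for convolutions gives
\[
\|\mathcal Q(Gw,\tilde w)\|_{\cH^s}\lesssim\|w\|_{\cY^s}\|\tilde w\|_{\cY^1}+\|w\|_{\cY^1}\|\tilde w\|_{\cY^s}.
\]
Now apply \eqref{XY}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Consider the map
\[
w\longmapsto-\mathcal S\big(\mathcal R+\mathcal Ew+\mathcal Q(Gw,w)\big).
\]
By Proposition \ref{prop.lin} and Lemma \ref{lem.nl}, it preserves a ball $\|w\|_{\cX^s}\le C\sqrt\eps$ when $\eps$ is small. Its Lipschitz constant on this ball is $O(\eps^{1/8})$, so it has a fixed point $w$. By \eqref{expand}, $\psi=\Psi^\eps+Gw$ satisfies $\mathcal F(\psi)=0$ on $I\times\R_+$. For $x\in I$ and $\sqrt\eps y\le Y_0$ we have $j=\log q_e^2$, so $\psi$ solves \eqref{vort} there. It therefore defines a solution of \eqref{NS}. By elliptic regularity, this solution is smooth in $\Omega$ and up to the wall.

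By \eqref{XY} and \eqref{point}, for $m\le M$,
\[
|\p_x^m\phi_x|+|\p_x^m\phi_y|+|\p_x^m\phi_{yy}|\lesssim\|w\|_{\cY^{M+1}}\lesssim\sqrt\eps.
\]
The definition of $\Psi^\eps$ gives $|\p_x^m(\Psi^\eps_{yy}-U_y)|\lesssim\sqrt\eps$. Together with \eqref{app}, these bounds prove \eqref{main2} and $|v^\eps|\lesssim1$. Then \eqref{scaled} gives \eqref{main1}. The description of $\{u^\eps<0\}$ follows from \eqref{main2}, because both zeros of $U(x,\cdot)$ are simple.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.FS}]
Take $I'\subset(-x_0,\infty)$, and take $Y_0$ small enough that $Z$ is injective. Here $\beta=\mathsf b/(2(x+x_0))$, and \eqref{Pr} reduces to \eqref{FS}. We have
\[
\big(f''e^{\int f}\big)'=-\mathsf b(1-f'^2)e^{\int f}>0.
\]
So $f''$ changes sign exactly once, and $f'$ has exactly one positive zero. At this zero $f<0$ and $f''>0$, whence $f'''=-ff''-\mathsf b>0$. This proves \eqref{nondeg}. The same identity shows that $f''$ decays exponentially. Differentiating \eqref{FS} gives the decay of all higher derivatives, and hence \eqref{decay}.
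\end{proof}

\end{document}
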